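\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\mathrm{LD}}
\newcommand{\fp}{\mathrm{FP}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{The Franz--Parisi Criterion and Markov Chains from a Cold Start}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lower bounds against Markov chain Monte Carlo (MCMC) in high dimensional inference usually come from a free energy barrier, and they apply only to an initial state chosen after seeing the data. We show that the Franz--Parisi and low-degree criteria also control chains from a \emph{cold start}, that is, from any initial state that does not depend on the data. For a chain obeying detailed balance, the probability of finding the signal within $e^{\Omega(D)}$ steps is at most a constant times the degree-$D$ advantage times the heat that the chain dissipates. The heat is typically polynomial in the dimension, however long the chain runs. The underlying inequality requires neither Gaussian noise, nor symmetry, nor local moves. It covers simulated annealing and lifted chains, and its linear dependence on the heat cannot be improved to a smaller power. We deduce superpolynomial cold-start lower bounds for tensor PCA, sparse PCA and planted clique. We also show that in tensor PCA of order $p$ a free energy barrier persists at every temperature up to signal strength $n^{(p-1)/2}$.
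\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In many inference problems there is a range of signal strengths where the signal can be found by exhaustive search but no efficient algorithm is known. Two of the main sources of evidence that such a range is truly hard are lower bounds against low-degree polynomials~\cite{KWB} and barriers in free energy landscapes. Bandeira, El Alaoui, Hopkins, Schramm, Wein and Zadik~\cite{FP} connected the two. In Gaussian additive models, they showed that low-degree hardness is essentially equivalent to their Franz--Parisi (FP) criterion. They also showed that it creates a barrier, so that local Markov chains need exponential time to reach the signal.

Their conclusion, like most MCMC lower bounds since Jerrum's~\cite{Jer}, comes with a caveat. A barrier traps a chain that starts from the Gibbs measure conditioned on having little overlap with the signal. It therefore produces \emph{some} bad initial state, which depends on the data. In practice the chain starts from a fixed or uniformly random state. At low temperature such a state is exponentially atypical for the Gibbs measure. The chain then makes a long descent through a rugged landscape, and the barrier does not prevent it from drifting towards the signal on the way down.

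Two obvious remedies fail. Comparing the initial law with the Gibbs measure costs a factor exponential in their relative entropy, which is usually far larger than the height of the barrier. Comparing the trajectory with the trajectory on pure noise costs a factor proportional to the running time, so it gives only polynomial lower bounds.

\paragraph{\bf Main Contributions}
We prove a comparison between the planted and null dynamics whose cost is \emph{linear} in the relative entropy, and whose main term does not depend on the running time (Theorem~\ref{thm:main}). It has the following consequences.
\begin{enumerate}
\item[(i)] In Gaussian additive models, FP-hardness and low-degree hardness with a polynomially small advantage imply that MCMC and simulated annealing fail from every cold start for $e^{\Omega(D)}$ steps (Theorems~\ref{thm:fp} and~\ref{thm:ld}). A version holds for every prior and every lifted state space (Theorem~\ref{thm:lift}).
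\item[(ii)] In tensor PCA of order $p$, at the usual spin glass temperatures, cold-start dynamics fail for stretched exponential time whenever $\lambda=o(n^{p/2-1})$ (Corollary~\ref{cor:tensor}). For $p\ge5$ this goes polynomially beyond the threshold $n^{p/4}$ of efficient algorithms.
\item[(iii)] In sparse PCA with sparsity $k=n^\theta$, $\theta<4/11$, MCMC for the posterior needs time $\exp(\tilde\Omega(k^2/\lambda^2))$ from a cold start throughout the hard phase (Corollary~\ref{cor:spca}). This matches the best known algorithms up to logarithmic factors in the exponent.
\item[(iv)] The method applies to additive noise of any law and to planted clique (Corollary~\ref{cor:clique}). Extending the MCMC lower bound beyond Gaussian noise was left open in~\cite{FP}.
\end{enumerate}
The paper~\cite{FP} also asks whether some MCMC method always reaches the low-degree threshold. By a separate argument, we show that in Rademacher tensor PCA no local chain for the Gibbs measure does so from a worst-case start, at any temperature (Theorem~\ref{thm:barrier}).

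The cold-start results have a price. We need the low-degree advantage to be small compared with the inverse of the heat, and not merely bounded. Section~\ref{sec:counter} shows that this is unavoidable in the generality of Theorem~\ref{thm:main}. In sufficiently sparse models it costs nothing. In dense models it costs a polynomial factor in the signal strength (Remark~\ref{rem:limits}).

\subsection{Setting and Definitions}

Let $\cX$ be a finite state space with a strictly positive probability measure $\pi$. Let $q$ be a Markov kernel that is reversible for $\pi$, the \emph{proposal}. Let $a:\R\to(0,1]$ be a nondecreasing \emph{acceptance rule} with $a(t)=e^t a(-t)$. Examples are the Metropolis rule $\min(1,e^t)$ and the Glauber rule $e^t/(1+e^t)$. None of these objects depends on the data. A \emph{log-weight} $W:\cX\to\R$ defines a kernel and a Gibbs measure,
\[
P_W(x,y)=q(x,y)\,a\big(W(y)-W(x)\big)\quad (y\ne x),\qquad \nu_W(x)\propto\pi(x)e^{W(x)} .
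\]
The remaining mass of $P_W(x,\cdot)$ stays at $x$. The kernel $P_W$ is reversible for $\nu_W$.

\begin{definition}[Run]
A \emph{run} is specified by an initial law $\rho_0$, log-weights $W_1,\dots,W_K$, and numbers $T_1,\dots,T_K>1$. It starts from $\rho_0$ and goes through stages $1,\dots,K$ in order. At each tick of stage $k$, the stage ends with probability $1/T_k$, and otherwise the state moves according to $P_{W_k}$. The \emph{mean duration} is $T=\sum_kT_k$. Only the log-weights may depend on the data.

An \emph{annealing run on $G:\cX\to\R$ up to $\beta$} is a run with $W_k=\beta_kG$, for fixed $0\le\beta_1\le\dots\le\beta_K\le\beta$.
\end{definition}

\begin{remark}[Fixed temperature and time]\label{rem:fixed}
Take $K=1$ and $T_1=2t$. The run makes at least $t$ moves with probability at least $1/2$, independently of what those moves are. So each bound below on the probability that a run visits a set also bounds, up to a factor $2$, the probability that the ordinary chain visits it within $t$ steps.
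\end{remark}

We compare the actual, \emph{planted}, run with a \emph{null} run that knows nothing about the signal $u$.

\begin{assumption}[Null Coupling]\label{as:coupling}
The signal $u$ and the planted log-weights $(W_k)$ are defined on a common probability space with null log-weights $(W_k^0)$ that are independent of $u$. There are a set $B_u\subseteq\cX$ and a function $v_u$, both determined by $u$, and a number $\Lambda\ge0$, such that
\[
|W_k(x)-W_k^0(x)|\le v_u(x)\le\Lambda\qquad\text{for all $k$ and all $x\notin B_u$.}
\]
We put
\[
\gamma=\max_x\E\big[\Ind_{x\notin B_u}(\cosh v_u(x)-1)\big],\qquad \eps=\max_x\Pr(x\in B_u).
\]
\end{assumption}

The set $B_u$ should be thought of as the states of high overlap with the signal. Nothing is assumed about the log-weights there. The quantity $\gamma$ is an exponential moment restricted to low overlaps, and it plays the role of the FP criterion.

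\begin{definition}[Heat]
Given the null log-weights, let $\rho_k$ be the law of the null run at the end of stage $k$, and let $\nu_k=\nu_{W^0_k}$. The \emph{heat} is
\[
\ell=\E\sum_{k=1}^K\big[\KL(\rho_{k-1}\|\nu_k)-\KL(\rho_k\|\nu_k)\big].
\]
\end{definition}

Bounding the heat requires no understanding of the dynamics. For $K=1$ it is at most $\E\,\KL(\rho_0\|\nu_1)$. For annealing we have the following bound, proved in Section~\ref{sec:basic}.

\begin{lemma}\label{lem:heatbound}
If the null run is an annealing run on $G^0$ up to $\beta$, then
\[
\ell\le\KL(\rho_0\|\pi)+\beta\,\E[\max G^0-\min G^0].
\]
\end{lemma}

\begin{theorem}[Cold-Start Comparison]\label{thm:main}
Under Assumption~\ref{as:coupling}, for any set $E\subseteq\cX$, which may depend on $u$,
\[
\Pr(\text{the planted run visits $B_u$ or ends in $E$})\le\tfrac32\Pr(\text{the null run ends in $E$})+4\gamma\,(K+\ell)+3e^{\Lambda}\eps\,T .
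\]
\end{theorem}

The proof is in Section~\ref{sec:pf-main}. The running time enters only through the last term, which accounts for finding $B_u$ by chance. In our applications $e^\Lambda\eps$ is exponentially small.

\subsection{Relation to Earlier MCMC Lower Bounds}

Barriers have been established for planted clique~\cite{Jer,GZ}, tensor PCA~\cite{BGJ}, sparse PCA~\cite{BWZ}, sparse tensor PCA~\cite{CSZ}, and Gaussian additive models with a transitive symmetry~\cite{FP}. They give lower bounds from a worst-case or conditioned Gibbs start. Jerrum asked about the natural start for his chain on cliques, and Chen, Mossel and Zadik~\cite{CMZ} answered this for a wide range of temperatures. Other cold-start results include~\cite{GJX}, also for planted clique, and~\cite{BMNW}, for certain unimodal posteriors. These arguments use the specific geometry of their models. To our knowledge, no general criterion for cold-start hardness was known. Nor do we know of an earlier superpolynomial cold-start lower bound in the hard phase of tensor PCA or sparse PCA at glassy temperatures.

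Our theorems concern the \emph{state} of the chain. Statistics accumulated along the trajectory can be more informative, as in the averaged chains of Das and Schramm~\cite{DS}. Other rigorous consequences of low-degree hardness are studied in~\cite{HKK}.

\subsection{Relation to Statistical Physics}

The number $\ell$ is the total entropy production of the null run. The idea behind Theorem~\ref{thm:main} is as follows. Split the expected number of jumps across each edge into a symmetric \emph{traffic} and an antisymmetric \emph{current}. The traffic grows with time, but only the current determines where the run ends. Adding a potential $V$ to the log-weight, and reweighting the occupation measure by $e^V$, multiplies both directions of each edge by the same factor. The original current can be restored at a cost proportional to $V^2\cdot\text{current}^2/\text{traffic}$. The sum of $\text{current}^2/\text{traffic}$ over all edges is bounded by the entropy production.

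The ratio $\text{current}^2/\text{traffic}$ is the central quantity in the proof of the thermodynamic uncertainty relation by Gingrich, Horowitz, Perunov and England~\cite{GHPE}. A related bound on steady-state linear response to symmetric perturbations of the rates appears in~\cite{PAE}, and entropy estimates between diffusions with different coefficients appear in~\cite{BRS}. The same entropy budget is used in~\cite{LMRRW} to prove positive results for slowly mixing chains. What we add is a nonperturbative, transient inequality for perturbations of the energy, and its use for lower bounds.

\section{The Gaussian Additive Model}

Here the observation is $Y=\lambda u+Z$, where $u\sim\mu$ and $Z\sim\mathcal N(0,I_N)$ are independent, and $\mu$ has finite moments. Let $s=\ip{u,u'}$ be the overlap of two independent draws from $\mu$. Following~\cite{FP}, put
\[
\ld(D,\lambda)=\sum_{d=0}^D\frac{\lambda^{2d}\,\E s^d}{d!},\qquad
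\fp(D,\lambda)=\E\big[\Ind_{|s|\le\delta}\,e^{\lambda^2s}\big],
\]
where $\delta=\delta(D)=\sup\{t\ge0:\Pr(|s|\ge t)\ge e^{-D}\}$. The first quantity is the squared norm of the degree-$D$ likelihood ratio, and we call $\ld-1$ the \emph{advantage}. We have $\Pr(|s|>\delta)\le e^{-D}$ by continuity of measure, and $\E s^d=\|\E u^{\otimes d}\|^2\ge0$ for all $d$.

Each state $x$ carries a feature vector $\phi(x)\in\R^N$ with $\|\phi(x)\|\le1$. We consider annealing runs on $G(x)=\ip{Y,\phi(x)}$ up to $\beta$, and the null run uses $G^0(x)=\ip{Z,\phi(x)}$. Assumption~\ref{as:coupling} then holds with
\[
v_u(x)=\beta\lambda\,|\ip{u,\phi(x)}|,
\]
for any set $B_u$ outside which $v_u\le\Lambda$. If $\pi$ is uniform, Lemma~\ref{lem:heatbound} gives, for every initial law,
\begin{equation}\label{eq:heatgam}
\ell\le\log|\cX|+2\beta\sqrt{2\log|\cX|}.
\end{equation}
In the MCMC bounds of Sections~\ref{sec:cold} and~\ref{sec:tensor}, Gaussianity is used only for~\eqref{eq:heatgam}. For any other noise independent of $u$, one uses Lemma~\ref{lem:heatbound} instead.

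\subsection{FP-Hard Implies Cold-Start Hard}\label{sec:cold}

We begin with the setting of~\cite{FP}, which we call the \emph{transitive setting}. The prior $\mu$ is uniform on a finite set $S$ of unit vectors, and the orthogonal maps preserving $S$ act transitively on it. We take $\cX=S$, $\pi=\mu$ and $\phi(x)=x$. For each fixed $x\in S$, the variable $\ip{u,x}$ then has the law of $s$. At $\beta=\lambda$ the Gibbs measure is the posterior.

\begin{theorem}[FP-Hard Implies Cold-Start Hard]\label{thm:fp}
In the transitive setting, let $\delta=\delta(D)$. Any annealing run up to $\beta$ visits a state with $|\ip{u,x}|>\delta$ with probability at most
\[
4(K+\ell)\,\E\big[\Ind_{|s|\le\delta}\big(\cosh(\beta\lambda s)-1\big)\big]+3Te^{\beta\lambda\delta-D}.
\]
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:main} with $B_u=\{x:|\ip{u,x}|>\delta\}$, $\Lambda=\beta\lambda\delta$ and $E=\emptyset$.
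\end{proof}

When $s$ is symmetric, the expectation above equals $\fp(D,\sqrt{\beta\lambda})-\Pr(|s|\le\delta)$. It is the excess of the FP criterion over its value with no signal.

\begin{theorem}[LD-Hard Implies Cold-Start Hard]\label{thm:ld}
In the transitive setting, let $D\ge2$ be even. Any annealing run up to $\beta$ with $T\le e^{D/3}$ visits a state with $|\ip{u,x}|>D/(2\beta\lambda)$ with probability at most
\[
11\,(K+\ell)\big(\ld(D,\sqrt{2\beta\lambda})-1\big).
\]
\end{theorem}

The proof is in Section~\ref{sec:pf-ld}. The effective signal strength $\sqrt{2\beta\lambda}$ and the time $e^{\Omega(D)}$ are essentially those of the worst-case bound in~\cite{FP} for general overlaps. The initial state is now arbitrary, and the moves need not be local.

One may try to do better by enlarging the state space with replicas, temperature variables, extra parameters or memory. The next result covers every such design whose log-weight is linear in the data. It also covers every way of reading an answer from the final state.

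\begin{theorem}[Lifted Chains]\label{thm:lift}
There is an absolute constant $C$ with the following property. Let $\mu,\cX,\pi,q,\phi$ be arbitrary, and let $D\ge2$ be even. For any annealing run up to $\beta$ with $T\le e^{D/3}$, and any $E\subseteq\cX$,
\[
\Pr(\text{the planted run ends in }E)\le\tfrac32\Pr(\text{the null run ends in }E)+C(K+\ell)\sqrt{\ld(D,\beta\lambda)-1}.
\]
\end{theorem}

The proof is also in Section~\ref{sec:pf-ld}. The null run is the same algorithm applied to pure noise. So a chain whose final state achieves strong detection must either run for time $e^{D/3}$ or have $K+\ell=\Omega\big((\ld(D,\beta\lambda)-1)^{-1/2}\big)$.

\subsection{Application: Tensor PCA}\label{sec:tensor}

Fix $p\ge3$. Let $\cX=\{\pm1\}^n$ with uniform $\pi$, let $\phi(x)=n^{-p/2}x^{\otimes p}$, and let $u=\phi(x^*)$ for a uniformly random $x^*$. Recovery is statistically possible for $\lambda\gg\sqrt n$, and the low-degree threshold is $n^{p/4}$ up to logarithmic factors~\cite{KWB}. In this normalization, the usual temperatures of the $p$-spin model, including its glassy phase, correspond to $\beta=\Theta(\sqrt n)$.

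\begin{corollary}\label{cor:tensor}
Suppose $\beta\ge\sqrt n$ and $\beta^3\lambda^2=o(n^{p-1/2})$. Put
\[
M=\big(n^{p/2}/(8\beta\lambda)\big)^{2/(p-2)}.
\]
Consider any annealing run up to $\beta$ with $K\le\beta\sqrt n$ and $T\le e^{M/4}$. With probability $1-o(1)$, every state that it visits satisfies $|\ip{x,x^*}|\le\sqrt{Mn}$.
\end{corollary}

\begin{proof}
Put $g=\ip{x,x^*}/\sqrt n$ and $b=\beta\lambda n^{-p/2}$, so that $v_u(x)=b|g|^p$. Hoeffding's inequality gives $\Pr(|g|>t)\le2e^{-t^2/2}$. Take $B_u=\{x:g^2>M\}$, so that $\eps\le2e^{-M/2}$. Outside $B_u$ we have $v_u\le g^2/8\le M/8=:\Lambda$. Since $\cosh v-1\le v^2e^v/2$ for $v\ge0$,
\[
\gamma\le\tfrac12b^2\,\E\big[g^{2p}e^{g^2/8}\big]=O(b^2).
\]
By~\eqref{eq:heatgam}, $K+\ell=O(\beta\sqrt n)$. Theorem~\ref{thm:main} bounds the probability of visiting $B_u$ by $O(b^2\beta\sqrt n)+6e^{-M/8}$. The hypothesis says that $b^2\beta\sqrt n\to0$. It follows that $b\to0$ and $M\to\infty$, so both terms vanish.
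\end{proof}

For $\beta=\Theta(\sqrt n)$ and $\sqrt n\ll\lambda\ll n^{p/2-1}$, the normalized overlap therefore stays $o(1)$ for time
\[
\exp\Big(\Omega\big((n^{(p-1)/2}/\lambda)^{2/(p-2)}\big)\Big).
\]
For the posterior, $\beta=\lambda$, the corollary applies when $\sqrt n\ll\lambda\ll n^{(2p-1)/10}$. There the exponent $M$ is of order $(n^{p/2}/\lambda^2)^{2/(p-2)}$, which is the low-degree prediction.

\begin{remark}[What is not proved]\label{rem:limits}
The expected threshold for local dynamics is $n^{(p-1)/2}$; see~\cite{BGJ} for the spherical model. At spin glass temperatures, Corollary~\ref{cor:tensor} falls short of this by a factor $\sqrt n$. It says nothing about the hard phase when $p=3$, and it weakens as $\beta$ grows. We also do not treat diffusions, or annealing schedules with deterministic stage lengths.
\end{remark}

\subsection{A Barrier at Every Temperature}

For a worst-case start we can reach $n^{(p-1)/2}$ at all temperatures. The barrier of~\cite{FP} requires $\beta\lambda\delta(D)\lesssim D$, which deteriorates as $\beta$ grows. The next theorem shows that, in tensor PCA, $\beta$ can be replaced in this condition by $\min(\beta,\sqrt n)$. Write $\nu_\beta(x)\propto e^{\beta\ip{Y,\phi(x)}}$.

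\begin{theorem}[Barrier at Every Temperature]\label{thm:barrier}
For $p\ge3$ and $\eta\in(0,1)$ there is $c>0$ such that the following holds. Let $\beta\ge0$, let $1/c\le D\le n/4$, and let $\lambda\le c\,n^{(p-1)/2}D^{1-p/2}$. Put
\[
A=\{x:|\ip{x,x^*}|\le\sqrt{Dn}\},\qquad B=\{x:\sqrt{Dn}<|\ip{x,x^*}|\le2\sqrt{Dn}\}.
\]
With probability at least $1-\eta$,
\[
\frac{\nu_\beta(B)}{\nu_\beta(A)}\le\exp\big(-cD\max(1,\beta/\sqrt n)\big).
\]
\end{theorem}

The proof is in Section~\ref{sec:pf-barrier}. Consider any chain with stationary law $\nu_\beta$ that flips at most $\sqrt{Dn}/2$ coordinates per step. It cannot leave $A$ without entering $B$. Started from $\nu_\beta$ conditioned on $A$, it enters $B$ within $t$ steps with probability at most $t\,\nu_\beta(B)/\nu_\beta(A)$, by stationarity and a union bound. So no choice of temperature brings such a chain near the low-degree threshold.

Tsirkas, Wang and Zadik~\cite{TWZ} note that for dense tensor PCA such barriers had been proved only in restricted ranges of temperature. The threshold $n^{(p-1)/2}$ is the square of the low-degree threshold divided by the statistical one. Chen, Sheehan and Zadik~\cite{CSZ} observed the same relation in sparse tensor PCA.

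\section{Planted Sparse Models}

Now the signal $u$ is a uniformly random $k$-subset of $[n]$. The states are the $k'$-subsets of $[n]$, and $\pi$ is uniform. In these models a typical state does not feel the signal at all, so $\gamma$ is polynomially small without any loss in the signal strength.

\begin{theorem}[Sparse Planted Signals]\label{thm:sparse}
Suppose there are null log-weights independent of $u$, and a number $b>0$, such that in every stage
\[
|W(x)-W^0(x)|\le b\binom{|x\cap u|}{2}\qquad\text{for all }x.
\]
Suppose $\kappa:=kk'/n\le1/4$. Let $\eta\in(0,1/2]$ and $m=1+\lfloor2\eta\log(1/\kappa)/b\rfloor$. If $T\le\exp(\eta\log^2(1/\kappa)/b)$, then the run visits a state with $|x\cap u|>m$ with probability at most
\[
8\kappa^{2-2\eta}(K+\ell)+3\kappa .
\]
\end{theorem}

\begin{proof}
Fix $x$ and write $j=|x\cap u|$. A union bound gives $\Pr(j\ge i)\le\binom{k'}{i}(k/n)^i\le\kappa^i$. Take $B_u=\{x:j>m\}$, so that $\eps\le\kappa^{m+1}$. For $j\le m$ we have $v_u=b\binom j2\le\eta j\log(1/\kappa)$, and $v_u=0$ if $j\le1$. So we may take $e^\Lambda=\kappa^{-\eta m}$, and
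\[
\gamma\le\sum_{j\ge2}\kappa^{(1-\eta)j}\le2\kappa^{2-2\eta}.
\]
Finally $T\le\kappa^{-m/2}$, so $e^\Lambda\eps T\le\kappa$. Apply Theorem~\ref{thm:main}.
\end{proof}

\subsection{Application: Sparse PCA}

Take $k'=k$. Let $\phi(x)\in\R^{\binom n2}$ be the indicator of the pairs inside $x$, scaled to unit norm, and observe $Y=\lambda\phi(u)+Z$. For $k\ll\sqrt n$, the conjectured hard phase is $\sqrt k\ll\lambda\ll k$, up to logarithmic factors. The best known algorithms there take time $\exp(\tilde O(k^2/\lambda^2))$~\cite{DKWB}.

\begin{corollary}\label{cor:spca}
Let $k=\lfloor n^\theta\rfloor$ with $0<\theta<4/11$. There is $c=c(\theta)>0$ such that the following holds for all $\lambda>0$ and $0<\beta\le k$. Consider any annealing run on $\ip{Y,\phi(x)}$ up to $\beta$ with
\[
K\le k^{3/2},\qquad T\le\exp\Big(\frac{c\,k^2\log^2n}{\beta\lambda}\Big).
\]
With probability $1-o(1)$, every state that it visits satisfies $|x\cap u|\le1+k^2\log n/(\beta\lambda)$.
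\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:sparse} with $b=\beta\lambda/\binom k2$ and $\kappa\le n^{2\theta-1}$. By~\eqref{eq:heatgam}, $K+\ell=O(k^{3/2}\log n)$. Since $2(2\theta-1)+3\theta/2<0$, a small enough $\eta$ makes $\kappa^{2-2\eta}(K+\ell)=o(1)$.
\end{proof}

In particular, take $\beta=\lambda$ with $\sqrt{k\log n}\ll\lambda\le k$. From any cold start, MCMC for the posterior keeps overlap $o(k)$ for time $\exp(\Omega(k^2\log^2n/\lambda^2))$. A bound of this form from a worst-case start is due to Ben Arous, Wein and Zadik~\cite{BWZ}.

\subsection{Application: Planted Clique}

Draw a graph from $\mathbb G(n,1/2)$ and add all edges inside $u$. Let $G(x)$ be the number of edges inside $x$. The resulting Gibbs measures on $k'$-subsets were studied in~\cite{GZ}.

\begin{corollary}\label{cor:clique}
Let $k\le n^\theta$ and $k'\le n^{\theta'}$, where $\theta,\theta'>0$ and $4\theta+7\theta'<4$. There is $c>0$ such that the following holds for $0<\beta\le\log n$. Consider any annealing run on $G$ up to $\beta$ with $K\le n^{\theta'}$ and $T\le\exp(c\log^2n/\beta)$. With probability $1-o(1)$, every state that it visits satisfies $|x\cap u|\le1+\log n/\beta$.
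\end{corollary}

\begin{proof}
Let $G^0$ count the edges before planting. It is independent of $u$, and $0\le G(x)-G^0(x)\le\binom{|x\cap u|}2$. So Theorem~\ref{thm:sparse} applies with $b=\beta$. Hoeffding's lemma gives $\E[\max G^0-\min G^0]\le(k')^{3/2}\sqrt{\log n}$. Hence $K+\ell=O(n^{3\theta'/2}\log^2n)$ by Lemma~\ref{lem:heatbound}. We have $\kappa\le n^{\theta+\theta'-1}$ and $2(\theta+\theta'-1)+3\theta'/2<0$, so a small enough $\eta$ finishes the proof.
\end{proof}

\section{A Counterexample Without the Heat}\label{sec:counter}

One might hope that $\gamma=o(1)$ is enough for cold-start hardness. It is not, because a chain can spend heat to record many slightly biased coin flips.

\begin{proposition}\label{prop:counter}
For $\eta\to0$ there are instances of Assumption~\ref{as:coupling} with
\[
K=1,\qquad\gamma\le\eta^2,\qquad\ell\le\eta^{-2+o(1)},\qquad e^\Lambda\eps T=o(1),
\]
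in which the planted run visits $B_u$ with probability at least $1/2$. Hence $\ell$ cannot be replaced in Theorem~\ref{thm:main} by $\ell^{1-c}$ for any fixed $c>0$.
\end{proposition}

\begin{proof}
Assume $\eta\le1/4$. Let $d=\lceil\log^2(1/\eta)\rceil$, and let $u$ be uniform in $\{\pm1\}^d$. Let $L$ be the least odd integer above $25\eta^{-2}\log(10d)$, and put $M=dL$ and $\Gamma=10M$.

The states are the $\pm1$ strings of length at most $M$, viewed as a binary tree, with $\pi(\sigma)\propto\Gamma^{|\sigma|}$. The proposal goes to each child with probability $1/3$ and to the parent with probability $1/(3\Gamma)$, and otherwise stays. We use the Glauber rule, start at the root, and take $T=450M$. Let $W^0=0$, let $W=0$ at the root, and let
\[
W(\sigma_1,\dots,\sigma_j)=\eta\,\sigma_j\,u_{\lceil j/L\rceil}.
\]
Let $B_u$ be the set of leaves whose $i$-th block of $L$ symbols has majority $u_i$ for every $i$. We may take $v_u\equiv\Lambda=\eta$, and $\eps=2^{-d}$. Moreover $\ell\le\log(1/\pi(\text{root}))=O(M\log M)$. This gives the stated parameters.

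All acceptance probabilities lie in $[1/3,2/3]$. So from an internal node, the next move goes to the parent with probability at most $1/\Gamma$, and it takes at most $9/2$ steps on average. On $[-2\eta,2\eta]$ we have $(\log a)'=1-a\ge1/3$. Hence the odds in favour of the child with $\sigma_j=u_{\lceil j/L\rceil}$ are at least $e^{2\eta/3}$. Given the past and a move to a child, that child is chosen with probability at least $1/2+\eta/7$.

Each of the following now has probability at most $1/10$: a move to a parent before a leaf is reached; a direct descent with a wrong block majority, by the Azuma--Hoeffding inequality; a direct descent that takes more than $45M$ steps; and the end of the stage within $45M$ steps. If none occurs, the run visits $B_u$.
\end{proof}

\section{Proof of the Cold-Start Comparison}

\subsection{Basic Facts}\label{sec:basic}

We write $\rho(f)=\sum_x\rho(x)f(x)$.

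\begin{proof}[Proof of Lemma~\ref{lem:heatbound}]
For any $\rho$ we have $\KL(\rho\|\nu_k)=\KL(\rho\|\pi)-\beta_k\rho(G^0)+\log\pi(e^{\beta_kG^0})$. Put $e_k=\rho_k(G^0)-\min G^0\ge0$. The sum defining the heat equals
\[
\KL(\rho_0\|\pi)-\KL(\rho_K\|\pi)+\sum_{k=1}^K\beta_k(e_k-e_{k-1}).
\]
The last sum equals $\beta_Ke_K-\beta_1e_0-\sum_{k<K}(\beta_{k+1}-\beta_k)e_k$, which is at most $\beta(\max G^0-\min G^0)$.
\end{proof}

Fix a realization of $u$ and of all the log-weights. Write $P_k$ and $P_k'$ for the null and planted kernels of stage $k$, and put $V_k=W_k-W_k^0$. The \emph{null flux} is
\[
J_k(x,y)=(T_k-1)\,\rho_k(x)P_k(x,y)\qquad(x\ne y).
\]
Stage lengths are geometric, so $T_k\rho_k=\rho_{k-1}+(T_k-1)\rho_kP_k$. Therefore, for every function $f$,
\begin{equation}\label{eq:balance}
\rho_k(f)-\rho_{k-1}(f)=\sum_{x\ne y}J_k(x,y)\big(f(y)-f(x)\big).
\end{equation}
The same relation shows that the support of $\rho_k$ contains that of $\rho_{k-1}$ and is closed under proposals. In particular, $J_k(x,y)>0$ if and only if $J_k(y,x)>0$. For such an unordered pair put
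\[
\sigma_k(x,y)=\frac{(J_k(x,y)-J_k(y,x))^2}{J_k(x,y)+J_k(y,x)},
\]
and put $\sigma_k(x,y)=0$ for all other pairs.

\begin{lemma}\label{lem:entropy}
We have $\sum_{\{x,y\}}\sigma_k(x,y)\le\frac12\big[\KL(\rho_{k-1}\|\nu_k)-\KL(\rho_k\|\nu_k)\big]$.
\end{lemma}

\begin{proof}
Let $f=\log(\rho_k/\nu_k)$ on the support of $\rho_k$, and $f=0$ elsewhere. By reversibility, $\log(J_k(x,y)/J_k(y,x))=f(x)-f(y)$ whenever the fluxes are positive. For positive numbers $\alpha,\alpha'$ we have $(\alpha-\alpha')^2/(\alpha+\alpha')\le\frac12(\alpha-\alpha')\log(\alpha/\alpha')$. Together with~\eqref{eq:balance}, this gives
\[
2\sum_{\{x,y\}}\sigma_k(x,y)\le\sum_{x\ne y}J_k(x,y)\big(f(x)-f(y)\big)=\rho_{k-1}(f)-\rho_k(f).
\]
Finally, $\rho_k(f)=\KL(\rho_k\|\nu_k)$ and $\rho_{k-1}(f)=\KL(\rho_{k-1}\|\nu_k)-\KL(\rho_{k-1}\|\rho_k)$.
\end{proof}

The next lemma is the reason that the symmetric traffic costs nothing.

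\begin{lemma}\label{lem:ratio}
For $x\ne y$ with $q(x,y)>0$, let $\omega_k(x,y)=e^{V_k(x)}P_k'(x,y)/P_k(x,y)$. Then $\omega_k(x,y)=\omega_k(y,x)$, and $\log\omega_k(x,y)$ lies between $V_k(x)$ and $V_k(y)$.
\end{lemma}

\begin{proof}
The number $\omega_k(x,y)$ is the ratio of $\pi(x)e^{W_k(x)}P_k'(x,y)$ to $\pi(x)e^{W_k^0(x)}P_k(x,y)$. Both are symmetric in $x$ and $y$, by reversibility. Suppose $V_k(x)\le V_k(y)$. Since $a$ is nondecreasing, $P_k'(x,y)\ge P_k(x,y)$ and $P_k'(y,x)\le P_k(y,x)$. Hence $e^{V_k(x)}\le\omega_k(x,y)=\omega_k(y,x)\le e^{V_k(y)}$.
\end{proof}

We will also use an elementary inequality. If $\omega,A>0$ and $\theta,z,d$ are real with $|z|\le2|d|$, then maximizing over $|d|$ gives
\begin{equation}\label{eq:quad}
(\omega-1)\theta z-\tfrac12\omega Ad^2\le\frac{2(\omega-1)^2\theta^2}{\omega A}=4(\cosh\log\omega-1)\frac{\theta^2}{A}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:pf-main}

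Keep the realization fixed, and write $B=B_u$. Let $p_k(x)$ be the probability that the \emph{planted} run, started from $x$ at the beginning of stage $k$, visits $B$ or ends in $E$. Put $p_{K+1}=\Ind_{B\cup E}$. Every $p_k$ equals $1$ on $B$. For $x\notin B$, conditioning on the first tick gives
\begin{equation}\label{eq:harm}
p_{k+1}(x)-p_k(x)+(T_k-1)\sum_{y\ne x}P_k'(x,y)\big(p_k(y)-p_k(x)\big)=0 .
\end{equation}
Let $\Phi(p)=p+p^2/2$ and $f_k=\Phi(p_k)$. For $p,p'\in[0,1]$, the increments $d=p'-p$ and $z=\Phi(p')-\Phi(p)$ satisfy
\begin{equation}\label{eq:taylor}
(1+p)\,d=z-d^2/2,\qquad|z|\le2|d|.
\end{equation}

We evaluate the planted functions $f_k$ against the \emph{null} laws $\rho_k$. Telescoping and using~\eqref{eq:balance},
\begin{equation}\label{eq:tele}
\rho_0(f_1)-\rho_K(f_{K+1})=-\sum_{k=1}^K\Big[\sum_x\rho_k(x)\big(f_{k+1}(x)-f_k(x)\big)+\sum_{x\ne y}J_k(x,y)\big(f_k(y)-f_k(x)\big)\Big].
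\end{equation}
Multiply~\eqref{eq:harm} by $\rho_k(x)e^{V_k(x)}(1+p_k(x))$, and sum over $x\notin B$. This gives, for each $k$,
\begin{equation}\label{eq:zero}
0=\sum_{x\notin B}\big(1+p_k(x)\big)\Big[\rho_k(x)e^{V_k(x)}\big(p_{k+1}(x)-p_k(x)\big)+\sum_{y\ne x}\omega_k(x,y)J_k(x,y)\big(p_k(y)-p_k(x)\big)\Big].
\end{equation}
Add~\eqref{eq:zero}, for every $k$, to the right side of~\eqref{eq:tele}. We group the terms of stage $k$ by states and by unordered pairs. States in $B$ and pairs inside $B$ contribute zero, and so do pairs with no flux. Write $\chi(x)=\Ind_{x\notin B}(\cosh v_u(x)-1)$.

\paragraph{\bf States outside $B$}
Let $d=p_{k+1}(x)-p_k(x)$ and $z=f_{k+1}(x)-f_k(x)$. By~\eqref{eq:taylor} and~\eqref{eq:quad}, the contribution of $x$ is
\[
\rho_k(x)\Big[(e^{V_k(x)}-1)z-\tfrac12e^{V_k(x)}d^2\Big]\le4\chi(x)\rho_k(x).
\]

\paragraph{\bf Pairs outside $B$}
Let $d=p_k(y)-p_k(x)$ and $z=f_k(y)-f_k(x)$. Put $\theta=J_k(x,y)-J_k(y,x)$ and $A=J_k(x,y)+J_k(y,x)$. By Lemma~\ref{lem:ratio}, both orientations carry the same factor $\omega=\omega_k(x,y)$. So by~\eqref{eq:taylor}, the contribution of $\{x,y\}$ is
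\[
-\theta z+\omega J_k(x,y)\big(z-\tfrac12d^2\big)+\omega J_k(y,x)\big(-z-\tfrac12d^2\big)=(\omega-1)\theta z-\tfrac12\omega Ad^2 .
\]
By~\eqref{eq:quad} and the second part of Lemma~\ref{lem:ratio}, this is at most $4(\chi(x)+\chi(y))\,\sigma_k(x,y)$.

\paragraph{\bf Pairs with $x\notin B$ and $y\in B$}
Here $p_k(y)=1$ and $0\le f_k(y)-f_k(x)\le3/2$. The contribution is at most
\[
\tfrac32J_k(y,x)+\omega_k(x,y)J_k(x,y)\big(1-p_k(x)^2\big)\le\tfrac32J_k(y,x)+e^\Lambda(T_k-1)\rho_k(x)q(x,y),
\]
where we used $V_k(x)\le\Lambda$ and $P_k'(x,y)\le q(x,y)$. The sum over all such pairs is at most
\[
(T_k-1)\big[\tfrac32\rho_k(B)+e^\Lambda(\rho_kq)(B)\big].
\]

\paragraph{\bf Putting it together}
We have $p_1\le f_1$ and $f_{K+1}=\frac32\Ind_{B\cup E}$. Therefore
\begin{align*}
\rho_0(p_1)\le{}&\tfrac32\rho_K(E)+\tfrac32\rho_K(B)+4\sum_k\rho_k(\chi)+4\sum_k\sum_{\{x,y\}}\big(\chi(x)+\chi(y)\big)\sigma_k(x,y)\\
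&+\sum_k(T_k-1)\big[\tfrac32\rho_k(B)+e^\Lambda(\rho_kq)(B)\big].
\end{align*}
Now take expectations. The left side becomes the probability that we want to bound. On the right, $\rho_k$ and $\sigma_k$ are functions of the null log-weights, while $B$ and $\chi$ are functions of $u$. These are independent. We may thus replace each $\chi(x)$ by $\gamma$, and each probability of $B$ by $\eps$. By Lemma~\ref{lem:entropy}, the two terms involving $\chi$ contribute at most $4\gamma K+4\gamma\ell$. The terms involving $B$ contribute at most $(\frac32+e^\Lambda)\eps T\le3e^\Lambda\eps T$. This proves the theorem. \qed

\section{Proofs for the Gaussian Additive Model}

\subsection{Proofs of Theorems~\ref{thm:ld} and~\ref{thm:lift}}\label{sec:pf-ld}

In both proofs we take $\Lambda=D/2$ and $B_u=\{x:v_u(x)>D/2\}$. For $0\le v\le D/2$, each term of the series for $\cosh v$ beyond degree $D$ is at most a quarter of the previous one. Hence
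\begin{equation}\label{eq:cosh}
\cosh v-1\le\frac43\sum_{j=1}^{D/2}\frac{v^{2j}}{(2j)!}.
\end{equation}
We also use the bound $D!\le e\sqrt D\,(D/e)^D$.

\begin{proof}[Proof of Theorem~\ref{thm:ld}]
Let $\Delta=\ld(D,\sqrt{2\beta\lambda})-1$. For each $x$, the variable $v=v_u(x)$ has the law of $\beta\lambda|s|$. The odd moments of $s$ are nonnegative, so
\[
\sum_{j=1}^{D/2}\frac{\E(2v)^{2j}}{(2j)!}\le\Delta .
\]
By~\eqref{eq:cosh}, $\gamma\le\Delta/3$. By Markov's inequality, $\eps\le\Delta\,D!/D^D\le e\sqrt D\,e^{-D}\Delta$. Thus $3e^\Lambda\eps T\le3e\sqrt D\,e^{-D/6}\Delta\le9\Delta$. Theorem~\ref{thm:main} gives the bound $\frac43(K+\ell)\Delta+9\Delta\le11(K+\ell)\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Let $\Delta=\ld(D,\beta\lambda)-1$. For $2\le2j\le D$, Cauchy--Schwarz gives
\[
\E\,v_u(x)^{2j}=(\beta\lambda)^{2j}\ip{\E u^{\otimes2j},\phi(x)^{\otimes2j}}\le(\beta\lambda)^{2j}\sqrt{\E s^{2j}}\le\sqrt{(2j)!\,\Delta}.
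\]
Since $\sum_{j\ge1}((2j)!)^{-1/2}<1$, inequality~\eqref{eq:cosh} gives $\gamma\le\frac43\sqrt\Delta$. By Markov's inequality, $\eps\le(2/D)^D\sqrt{D!\,\Delta}$. Therefore
\[
e^\Lambda\eps T\le(e\sqrt D)^{1/2}\big(2e^{1/3}/\sqrt D\big)^D\sqrt\Delta=O(\sqrt\Delta),
\]
uniformly in $D$. Apply Theorem~\ref{thm:main}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:barrier}}\label{sec:pf-barrier}

Let $G(x)=\ip{Z,\phi(x)}$, and let $G'$ be an independent copy. For nonempty $U\subseteq\cX$, define the Gaussian width $w(U)=\E\max_{x\in U}G'(x)$. Put $w=w(\cX)\le2\sqrt n$.

The first lemma says that near-maximizers form a set of small width. The rescaling in its proof is in the spirit of Ding, Eldan and Zhai~\cite{DEZ}.

\begin{lemma}\label{lem:width}
Let $h:\cX\to\R$ be integrable and independent of $G$ and $G'$, and let $t>0$. Then the random set $U=\{x:G(x)+h(x)\ge\max(G+h)-t\}$ satisfies $\E\,w(U)\le\sqrt{2tw}$.
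\end{lemma}

\begin{proof}
Let $\Psi(r)=\E\max(rG+h)$. For $r\ge1$ we have $\Psi(r)\le\Psi(1)+(r-1)w$. For any $\alpha>0$, restricting the maximum to $U$ gives
\[
\Psi(1)+\tfrac12\alpha^2w\ge\Psi\big(\sqrt{1+\alpha^2}\big)=\E\max(G+\alpha G'+h)\ge\Psi(1)-t+\alpha\,\E\,w(U).
\]
Choose $\alpha=\sqrt{2t/w}$.
\end{proof}

The second lemma says that a set of small width cannot correlate with an independent signal. We use Talagrand's comparison theorem, which combines the generic chaining bound with the majorizing measure theorem~\cite[Chapter~2]{Tal}. It states the following. Let $G'$ be a centered Gaussian process on a finite set $U$. Suppose a process $X$ satisfies
\[
\Pr(|X_x-X_y|>r)\le2\exp\Big(-\frac{r^2}{2\,\E(G'(x)-G'(y))^2}\Big)
\]
for all $x,y\in U$ and $r>0$. Then $\E\max_{x,y}|X_x-X_y|\le C\,\E\max_xG'(x)$, for an absolute constant $C\ge1$.

\begin{lemma}\label{lem:compare}
For every fixed nonempty $U\subseteq\cX$, we have $\E\max_{x\in U}|\ip{x,x^*}|/\sqrt n\le C\,w(U)+1$.
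\end{lemma}

\begin{proof}
Let $X_x=|\ip{x,x^*}|/\sqrt n$, so that $\E X_x\le1$. Given $x$ and $y$, put $R=\ip{x,y}/n$, and choose a sign $\xi$ with $\xi R=|R|$. Then $|X_x-X_y|\le|\ip{x-\xi y,x^*}|/\sqrt n$. By Hoeffding's inequality, the right side is sub-Gaussian with variance proxy
\[
2-2|R|\le2-2R^p=\E(G'(x)-G'(y))^2.
\]
Apply the comparison theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:barrier}]
Let $\nu^0\propto e^{\beta G}$ be the null Gibbs measure, which is independent of $x^*$. Put $Q=\nu^0(A^c)/\nu^0(A)$. On $A\cup B$, the signal term satisfies
\[
\lambda|\ip{u,\phi(x)}|\le\lambda\big(2\sqrt{D/n}\big)^p\le2^pcD/\sqrt n .
\]
Therefore
\begin{equation}\label{eq:tilt}
\nu_\beta(B)/\nu_\beta(A)\le Q\,\exp\big(2^{p+1}c\,\beta D/\sqrt n\big).
\end{equation}
We bound $Q$ in two ways.

First, as in~\cite{BGJ,FP}, we use Markov's inequality. We have $\E\,\nu^0(A^c)\le2e^{-D/2}$, so $\nu^0(A^c)\le(4/\eta)e^{-D/2}$ with probability at least $1-\eta/2$. If $c$ is small, then $D\ge1/c$ is large, and this implies $Q\le e^{-D/4}$.

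Second, suppose $\beta>0$. Let $t=c_1D/\sqrt n$, where $c_1=(\eta/(16C))^2$. Let $\beta h(x)$, $x\in\cX$, be independent standard Gumbel variables, and define $U$ as in Lemma~\ref{lem:width}. The set $U$ is independent of $x^*$. By Lemmas~\ref{lem:width} and~\ref{lem:compare} and Markov's inequality,
\[
\Pr(U\cap A^c\ne\emptyset)\le\frac{C\sqrt{2tw}+1}{\sqrt D}\le2C\sqrt{c_1}+\sqrt c\le\frac\eta4,
\]
provided $c\le(\eta/8)^2$. On the other hand, $U$ meets $A^c$ whenever $\max_{A^c}(G+h)+t\ge\max_A(G+h)$. By the Gumbel-max identity, given $Z$ and $x^*$ this event has probability $Qe^{\beta t}/(1+Qe^{\beta t})$. That is at least $1/2$ when $Q\ge e^{-\beta t}$. Hence $\Pr(Q\ge e^{-\beta t})\le\eta/2$.

Combining the two bounds, with probability at least $1-\eta$ we have
\[
\log Q\le-\max\big(D/4,\;c_1\beta D/\sqrt n\big).
\]
For $\beta=0$ this follows from the first bound alone. Take $c\le\min(1/8,\,c_1/2^{p+2})$. The exponential factor in~\eqref{eq:tilt} then cancels at most half of this exponent, and the theorem follows.
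\end{proof}

\end{document}
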